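\documentclass{amsart}
\usepackage{amssymb}
\usepackage{a4wide}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\Rl}{\mathbb{R}}
\newcommand{\Hm}{\mathbb{H}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Singularities of nonlinear diffusion systems with a convex potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The system $\partial_t u=\Delta(D\Phi(u))$, with $\Phi$ smooth and uniformly convex, is the vector-valued form of the nonlinear diffusion equation. Its stationary solutions are smooth, and its bounded weak solutions are known to be smooth when $\Phi$ is radial. We show that everywhere regularity fails for general $\Phi$ in all dimensions $d\geq 3$. A smooth bounded solution can become discontinuous in finite time, and a smooth solution can also become unbounded. The first example can be realised on $2\times 2$ Hermitian matrices with a unitarily invariant potential. In contrast, we prove everywhere regularity, for all dimensions and matrix sizes, when the nonlinearity is given by functional calculus.
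\end{abstract}

\maketitle

\section{Introduction}
Call a function $\Phi\in C^\infty(\Rl^m)$ a \emph{potential} if its Hessian satisfies $\nu\leq D^2\Phi\leq \nu^{-1}$ for some $\nu>0$. Every potential determines a uniformly parabolic system
\begin{equation}\label{system}
\partial_t u=\Delta\big(D\Phi(u)\big)
\end{equation}
for an $\Rl^m$-valued function $u$ of $(t,x)\in\Rl\times\Rl^d$. This is the gradient flow of the convex functional $\int\Phi(u)\,dx$ in $H^{-1}$, so monotonicity methods provide unique global weak solutions \cite{Brezis}. When $m=1$ these solutions are smooth, by the theorem of De Giorgi and Nash. This paper is concerned with whether they remain smooth when $m>1$.

The general theory of quasilinear parabolic systems gives smoothness away from a closed null set \cite{GG,GS}. Trokhimtchouk \cite{Trokhimtchouk} took up the question of everywhere regularity for \eqref{system}, and proved that bounded weak solutions have no singular points if $\Phi(u)$ depends only on $|u|$. Wiegner \cite{Wiegner} had earlier treated a related class of strongly coupled systems. To our knowledge, the problem for general potentials has remained open. We settle it in the negative.

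\subsection{Motivation: Multicomponent diffusion}
In Onsager's description of a mixture \cite{Onsager}, the vector $u$ of concentrations is driven by the gradients of the chemical potentials:
\begin{equation}\label{onsager}
\partial_t u=\dv(M\nabla v),\quad v=D\Phi(u).
\end{equation}
Here $\Phi$ is the free energy density and the mobility $M$ is a positive definite matrix. Equations of this kind are now called cross-diffusion systems with entropy structure. There is a broad existence theory for them \cite{Jungel}, and partial regularity is known for many \cite{BRZ}. The simplest case is that of a constant mobility, and a linear change of unknowns then turns \eqref{onsager} into \eqref{system}. Our results show that singularities can form in three dimensions even in this case.

\subsection{Motivation: Functions of matrices}
A second source of potentials is functional calculus. Let $\Hm_n$ be the space of Hermitian $n\times n$ matrices with the Hilbert--Schmidt inner product. Let $F$ be a potential on $\Rl$ and $\phi=F'$. The function $\Phi(u)=\tr F(u)$ is smooth on $\Hm_n$, with gradient $\phi(u)$. By the formula of L\"owner and Daletskii--Krein \cite[Theorem V.3.3]{Bhatia}, in a basis where $u=\mathrm{diag}(\lambda_1,\ldots,\lambda_n)$ we have
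\begin{equation}\label{lowner}
D^2\Phi(u)[X,X]=\sum_{i,j}\frac{\phi(\lambda_i)-\phi(\lambda_j)}{\lambda_i-\lambda_j}\,|X_{ij}|^2,
\end{equation}
where the quotient means $\phi'(\lambda_i)$ if $\lambda_i=\lambda_j$. So $\Phi$ is a potential, and \eqref{system} becomes
\begin{equation}\label{matrix_equation}
\partial_t u=\Delta\phi(u).
\end{equation}
Since $u$ need not commute with its derivatives, this system does not decouple into scalar equations. One may ask whether it nevertheless inherits the scalar regularity theory, and if so, whether unitary invariance is the reason.

\subsection{The difficulties with a constant mobility}
Singular solutions of general quasilinear parabolic systems are well known. They were constructed by Star\'a, John and Mal\'y \cite{SJM,SJ} for $d\geq3$ and by Mooney \cite{Mooney} for $d=2$. In such constructions one writes down the solution first and then fits a tensor of coefficients to it. We follow the same order, but \eqref{system} is rigid in two ways.

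First, if $u$ is stationary then $v=D\Phi(u)$ is harmonic. There is therefore no elliptic singularity to start from.

Second, the only coefficient at our disposal is a single convex function. The one-form $u\cdot dv$ must be exact, and convexity imposes an inequality on every \emph{pair} of points of space-time. Constraints of this type also occur in the singular minimisers of \v Sver\'ak and Yan \cite{SverakYan} and of Mooney and Savin \cite{MooneySavin}.

Our solution has two parts, neither of which satisfies the convexity constraint alone. Three components form a self-similar vector field which equals $x/|x|$ at the singular time. They satisfy the constraint for small and for large values of $|x|/\sqrt{-t}$. A fourth component of large amplitude enforces it in between. This component has to be cut off at infinity, and in dimension three a logarithmic cutoff does little enough damage to be absorbed by the other three.

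\subsection{Main results}
Weak solutions are defined in Section \ref{preliminaries_section}. Our principal result, proved in Section \ref{bounded_section}, is the following.

\begin{theorem*}
There exist a potential $\Phi$ on $\Rl^4$ and a bounded weak solution $u:\Rl\times\Rl^3\to\Rl^4$ of \eqref{system} which is smooth except at $(0,0)$ and satisfies
\[
u(0,x)=\Big(\frac{x}{|x|},0\Big).
\]
All derivatives of $u(-1,\cdot)$ are bounded, and $\Phi$ is invariant under $O(3)$ acting on the first three coordinates.
\end{theorem*}

Adding dummy variables and components gives examples for all $d\geq 3$ and $m\geq4$. For $d\leq 2$ a standard perturbation argument, recalled in Proposition \ref{two_dimensions}, shows that weak solutions are smooth. Thus everywhere regularity holds for all potentials if and only if $d\leq2$.

Boundedness can be lost as well. In Section \ref{unbounded_section} we deform the first example to obtain:

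\begin{theorem*}
For every sufficiently small $\beta>0$ there exist a potential $\Phi$ on $\Rl^5$ and a weak solution $u$ of \eqref{system} on $(-1,0)\times B(0,1)\subset\Rl\times\Rl^3$ with the following properties. It is smooth on the closed cylinder except at $(0,0)$, and for some $C>0$,
\[
C^{-1}(|x|^2+|t|)^{-\beta/2}\leq |u(t,x)|\leq C(|x|^2+|t|)^{-\beta/2}.
\]
\end{theorem*}

For the matrix equation the answer is positive, as we show in Section \ref{trace_section}.

\begin{theorem*}
Let $d,n\geq1$, and let $\phi\in C^\infty(\Rl)$ satisfy $\nu\leq\phi'\leq\nu^{-1}$ for some $\nu>0$. Every bounded $\Hm_n$-valued weak solution of \eqref{matrix_equation} is smooth.
\end{theorem*}

This includes the case of radial potentials (Remark \ref{radial_remark}). The Pauli matrices identify $\Rl^4$ with $\Hm_2$ in such a way that unitary conjugation rotates the first three coordinates. Hence the potential of the first theorem is a unitarily invariant function on $\Hm_2$. It follows that the third theorem cannot be extended from $\tr F(u)$ to general symmetric functions of the eigenvalues, even for $n=2$.

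\subsection{Outline of this paper}
\begin{itemize}
\item Section \ref{preliminaries_section} fixes notation and collects the standard regularity theory that we use.
\item Section \ref{extension_section} explains how to recover a potential from the values of its gradient on a submanifold.
\item Section \ref{bounded_section} contains the main construction.
\item Section \ref{unbounded_section} adds a fifth component and produces unbounded solutions.
\item Section \ref{trace_section} treats \eqref{matrix_equation}. It depends only on Section \ref{preliminaries_section}.
\end{itemize}

\section{Preliminaries}\label{preliminaries_section}
We reserve $\nabla$ and $\Delta$ for spatial derivatives. If $\Phi$ is a potential, so is its Legendre transform $\Psi$, with the same $\nu$, and $D\Psi$ is the inverse of $D\Phi$. So \eqref{system} can be written as
\[
\partial_tu=\Delta v,\quad u=D\Psi(v).
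\]
For $X=(t,x)$, let $Q_R(X)=(t-R^2,t)\times B(x,R)$, and let $Q_R=Q_R(0,0)$.

\subsection{Weak solutions}
\begin{definition}
A weak solution of \eqref{system} on a cylinder $Q$ is a distributional solution with $u,\nabla u\in L_2(Q)$. On an unbounded region we require this for every cylinder contained in the region. A weak solution on $Q_1$ is called regular if it is smooth and each of its derivatives is bounded on $Q_r$ for every $r<1$.
\end{definition}

Regularity in this sense also excludes singularities at the final time. Since \eqref{system} reads $\partial_tu=\dv(D^2\Phi(u)\nabla u)$, the interior Schauder theory for linear parabolic systems \cite{Campanato,Schlag} shows that a weak solution is regular as soon as it is H\"older continuous on each $Q_r$, $r<1$.

\begin{lemma}\label{strong}
Let $u$ be a weak solution on $Q_1$ and $v=D\Phi(u)$. Then $\partial_tu$, $\partial_tv$ and $\nabla^2v$ belong to $L_2(Q_r)$ for every $r<1$.
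\end{lemma}
\begin{proof}
Let $u_h$ and $v_h$ be the averages of $u$ and $v$ over the time interval $(t,t+h)$. Then $\partial_tu_h=\Delta v_h$, and $\partial_tu_h\cdot\partial_tv_h\geq\nu|\partial_tv_h|^2$ by the uniform convexity of $\Psi$. Let $\zeta$ be a smooth cutoff which vanishes near the parabolic boundary. Testing with $\zeta^2\partial_tv_h$ on $\{t<-h\}$ gives
\[
\nu\iint\zeta^2|\partial_tv_h|^2\leq\iint|\zeta\partial_t\zeta||\nabla v_h|^2+2\iint|\zeta\partial_tv_h||\nabla\zeta||\nabla v_h|.
\]
So $\zeta\partial_tv_h$ is bounded in $L_2$ as $h\to0$. This proves the assertion for $\partial_tv$, and hence for $\partial_tu=\Delta v$. Elliptic regularity gives it for $\nabla^2v$.
\end{proof}

\subsection{Criteria for regularity}
Let $E(X,R)$ be the mean of $|u-\bar u|^2$ over $Q_R(X)$, where $\bar u$ is the mean of $u$ over that cylinder. The next criterion is classical \cite{GG,GS}. We recall the argument because we also use it at the final time.

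\begin{lemma}\label{epsilon_regularity}
Let $u$ be a bounded weak solution on $Q_1$. If $\liminf_{R\to0}E(X,R)=0$ for every $X\in(-1,0]\times B(0,1)$, then $u$ is regular.
\end{lemma}
\begin{proof}
We claim that there are $\theta\in(0,\frac14)$ and $\varepsilon>0$ such that $E(X,R)<\varepsilon$ implies $E(X,\theta R)\leq\theta E(X,R)$. Suppose that for a given $\theta$ no $\varepsilon$ works. Rescaling gives uniformly bounded solutions $u_j$ on $Q_1$ which violate the conclusion, with $E_j:=E_{u_j}(0,1)\to0$. The functions $w_j=E_j^{-1/2}(u_j-\bar u_j)$ solve $\partial_tw_j=\dv(D^2\Phi(u_j)\nabla w_j)$.

Along a subsequence, $D^2\Phi(u_j)$ tends in $L_2$ to a constant matrix $M$. By the energy inequality and the Aubin--Lions lemma, we may assume that $w_j\to w$ in $L_2(Q_{1/2})$, where $\partial_tw=M\Delta w$. After diagonalising $M$ this is a family of heat equations. Hence $\theta\leq E_w(0,\theta)\leq C\theta^2$, with $C$ depending only on $d$ and $\nu$. This is false for small $\theta$, which proves the claim.

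For fixed $R$, the condition $E(X,R)<\varepsilon$ is open in $X$. Iterating the claim gives $E(X,\rho)\leq C\rho$ for small $\rho$, locally uniformly in $X$. By Campanato's characterisation of H\"older spaces, $u$ is H\"older continuous on each $Q_r$.
\end{proof}

The following uses the same perturbation of maximal regularity as \cite{CDF}.

\begin{proposition}\label{two_dimensions}
If $d\leq2$, then every weak solution on $Q_1$ is regular.
\end{proposition}
\begin{proof}
It suffices to take $d=2$. By Lemma \ref{strong} and the parabolic Sobolev embedding \cite[Chapter II]{LSU}, $v$ and $\nabla v$ lie in $L_4(Q_r)$ for $r<1$. Put $w=\zeta v$, with $\zeta$ as above, and $f=\partial_tw-\nu\Delta w$. Since $D^2\Psi(v)\partial_tv=\Delta v$, we have
\[
f=(1-\nu D^2\Psi(v))Tf+f_0,\quad T=\partial_t(\partial_t-\nu\Delta)^{-1},
\]
on $(-\infty,0)\times\Rl^2$. Here $f_0\in L_2\cap L_4$, and the matrix in front of $Tf$, extended by zero, has norm at most $1-\nu^2$. The operator $T$ is a contraction on $L_2$ and is bounded on $L_4$ \cite[Chapter IV]{LSU}. By interpolation, the Neumann series for $f$ converges in $L_2\cap L_p$ for some $p>2$. Thus $\partial_tw,\nabla^2w\in L_p$, and $w$ is H\"older continuous because $p>(d+2)/2$.
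\end{proof}

\subsection{Self-similar solutions}
In Sections \ref{bounded_section} and \ref{unbounded_section} we take $d=3$, and write $y=r\omega\in\Rl^3$ with $r=|y|$. The functions
\begin{equation}\label{self_similar}
u(t,x)=(-t)^{-\beta/2}U\Big(\frac{x}{\sqrt{-t}}\Big),\quad v(t,x)=(-t)^{-\beta/2}V\Big(\frac{x}{\sqrt{-t}}\Big),\quad t<0,
\end{equation}
satisfy $\partial_tu=\Delta v$ if and only if
\begin{equation}\label{profile_equation}
\mathcal{D}_\beta U=\Delta V,\quad\text{where }\mathcal{D}_\beta=\tfrac12(\beta+r\partial_r).
\end{equation}
For functions $g$ and $h$ of $r$, we have
\begin{equation}\label{radial_laplacians}
\Delta(g\omega)=\Big(g'+\frac{2g}{r}\Big)'\omega,\quad\Delta h=r^{-2}(r^2h')'.
\end{equation}

\section{Potentials with prescribed gradient}\label{extension_section}
In this section, $\Sigma$ is a compact connected Riemannian manifold, possibly with boundary.

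\begin{definition}
Smooth maps $U,V:\Sigma\to\Rl^m$ form a convex pair if $U\cdot dV=d\psi$ for some function $\psi$, and there is $c>0$ such that
\[
B(p,p'):=\psi(p')-\psi(p)-U(p)\cdot(V(p')-V(p))\geq c\dist(p,p')^2,\quad p,p'\in\Sigma.
\]
\end{definition}

Extension results like the next one are known; compare \cite{SverakYan,Ghomi,MooneySavin}. We prove the version that we need.

\begin{lemma}\label{extension}
If $(U,V)$ is a convex pair, then there is a potential $\Psi$ with $\Psi(V)=\psi$ and $D\Psi(V)=U$ on $\Sigma$. For any $\varepsilon>0$, it can be chosen so that
\begin{equation}\label{value_at_zero}
\Psi(0)\leq\max_\Sigma\,(\psi-U\cdot V)+\varepsilon.
\end{equation}
\end{lemma}
\begin{proof}
Adding $B(p,p')$ and $B(p',p)$ gives
\[
(U(p)-U(p'))\cdot(V(p)-V(p'))\geq2c\dist(p,p')^2.
\]
So $V$ is an embedding, and the quadratic form $dU\cdot dV$ is positive definite. Extend $U$, $V$ and $\psi$ smoothly a little beyond $\partial\Sigma$, keeping $V$ an embedding. For $\xi$ near $V(\Sigma)$, let $V(\pi\xi)$ be the nearest point to $\xi$ on the extended submanifold, and set
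\[
H(\xi)=\psi(\pi\xi)+U(\pi\xi)\cdot(\xi-V(\pi\xi))+M|\xi-V(\pi\xi)|^2.
\]
On $\Sigma$ we have $H(V)=\psi$, and $DH(V)=U$ because $d\psi=U\cdot dV$. Differentiating the last identity shows that $D^2H$ is positive definite on the tangent spaces of $V(\Sigma)$. There, the Hessian of the last term of $H$ is $2M$ times the normal projection. Hence $D^2H>0$ on $V(\Sigma)$ if the constant $M$ is large.

For every sufficiently small compact neighbourhood $\mathcal{N}$ of $V(\Sigma)$ and every sufficiently small $c_1>0$, we now have
\[
H(\xi')\geq P_\xi(\xi'):=H(\xi)+DH(\xi)\cdot(\xi'-\xi)+c_1|\xi'-\xi|^2,\quad\xi,\xi'\in\mathcal{N}.
\]
For $|\xi-\xi'|$ below a fixed threshold this is Taylor's theorem, and for the other pairs it follows by continuity from $B>0$.

Define $P=\sup_{\xi\in\mathcal{N}}P_\xi$ on $\Rl^m$. Then $P=H$ on $\mathcal{N}$, and $P-c_1|\cdot|^2$ is convex and globally Lipschitz. So each mollification $P_\delta$ of $P$ is a potential with $D^2P_\delta\geq2c_1$. Take a smooth cutoff $\chi$ supported in the interior of $\mathcal{N}$ and equal to $1$ near $V(\Sigma)$, and put $\Psi=\chi P+(1-\chi)P_\delta$. As $\delta\to0$, $P_\delta\to P$ in $C^2$ on the support of $\chi$. Thus $\Psi$ is a potential for small $\delta$. Taking $\mathcal{N}$, $c_1$ and $\delta$ small gives \eqref{value_at_zero}.
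\end{proof}

For unbounded solutions we need a homogeneous variant.

\begin{lemma}\label{homogeneous_extension}
Let $U,V:\Sigma\to\Rl^m$ be smooth, with $U\cdot V=1$ and
\[
U(p)\cdot V(p')\leq1-c\dist(p,p')^2,\quad p,p'\in\Sigma,
\]
for some $c>0$. For every $s_0>0$ there is a potential $\Psi$ such that $D\Psi(sV)=sU$ for all $s\geq s_0$.
\end{lemma}
\begin{proof}
The function $p'\mapsto U(p)\cdot V(p')$ is maximal at $p$. So $U\cdot dV=0$ in the interior of $\Sigma$, and by continuity everywhere. Thus $(U,V)$ is a convex pair with $\psi=0$, and Lemma \ref{extension} gives a potential $\Psi_0$ for it with $\Psi_0(0)<0$.

The convex body $\{\Psi_0\leq0\}$ contains the origin in its interior. Its boundary is smooth and positively curved, and passes through $V(p)$ with normal $U(p)$. Let $\mathfrak{n}$ be its Minkowski functional and $\Psi_1=\frac12\mathfrak{n}^2$. Away from the origin, $\Psi_1$ is smooth, and its Hessian is positive definite and homogeneous of degree zero. The vector $D\Psi_1(V)$ is parallel to $U$, and $D\Psi_1(V)\cdot V=1$ by Euler's identity. Hence $D\Psi_1(sV)=sU$ for all $s>0$.

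Finally, replace $\Psi_1$ near the origin by a mollification, using a cutoff supported in $\{\mathfrak{n}<s_0\}$. As in the previous proof, the result is a potential if the mollification is fine enough.
\end{proof}

\section{A bounded solution with an isolated singularity}\label{bounded_section}
We look for a solution of \eqref{profile_equation} with $\beta=0$ of the form
\begin{equation}\label{ansatz}
U=(a(r)\omega,\ \Lambda b(r)),\quad V=(g(r)\omega,\ \Lambda h(r)).
\end{equation}
There will be two parameters: the amplitude $\Lambda>0$, and a cutoff rate $\delta>0$ in the definition of $b$ and $h$.

\subsection{The first three components}
Fix a smooth positive function $a$ on $(0,\infty)$ such that
\[
a(r)=r\text{ near }0,\quad a(r)=1+2r^{-2}\text{ for }r\geq1,\quad\int_0^1s^3(a(s)-1)\,ds=4.
\]
Define
\[
g(r)=\frac{2}{3r^2}\int_0^rs^3(a(s)-1)\,ds+\frac r6\int_r^\infty(a(s)-1)\,ds.
\]

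\begin{lemma}\label{vector_part}
The fields $a\omega$ and $g\omega$ are smooth on $\Rl^3$, and $\mathcal{D}_0(a\omega)=\Delta(g\omega)$. Moreover, $g>0$ on $(0,\infty)$, $g'(0)>0$, and $g=a$ on $[1,\infty)$.
\end{lemma}
\begin{proof}
Differentiation gives
\[
g'+\frac{2g}r=\frac r2(a-1)+\frac12\int_r^\infty(a(s)-1)\,ds.
\]
The derivative of the right hand side is $\frac r2a'$, so the equation follows from \eqref{radial_laplacians}. For $r\geq1$, we have
\[
g(r)=\frac2{3r^2}(3+r^2)+\frac13=1+2r^{-2}.
\]
For $r\leq1$, the bound $a-1\geq-1$ gives $g\geq-\frac{r^2}6+\frac r6(1+r)=\frac r6$. Near zero, $g=\kappa r+\frac1{20}r^3$, where $\kappa=\frac16\int_0^\infty(a-1)\,ds\geq\frac16$.
\end{proof}

\subsection{The fourth component}
Fix a smooth function $k_*$ with $k_*(r)=r^5$ near $0$, $k_*'>0$ on $(0,2)$ and $k_*=1$ on $[2,\infty)$. Fix also a smooth nonincreasing function $\vartheta$ with $\vartheta=1$ on $(-\infty,0]$, $\vartheta=0$ on $[2,\infty)$ and $|\vartheta'|\leq1$. Define
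\[
k(r)=k_*(r)\,\vartheta\Big(\delta\log\frac r2\Big),\quad h(r)=-\int_r^\infty\frac{k(s)}{s^2}\,ds,\quad b(r)=-\int_r^\infty\frac{2k'(s)}{s^3}\,ds.
\]
Near zero, $h=h(0)+\frac14r^4$ and $b=b(0)+5r^2$. So $h$ and $b$ are smooth and compactly supported on $\Rl^3$. They satisfy $\Delta h=r^{-2}k'=\mathcal{D}_0b$, and therefore \eqref{ansatz} solves \eqref{profile_equation} with $\beta=0$.

On $(0,2)$, the derivatives $h'$ and $b'$ are positive and independent of $\delta$. On $[2,\infty)$, we have $0\leq h'\leq r^{-2}$ and $b'\geq-2\delta r^{-4}$. Let $q(r)=(1+r^2)^{-1/2}$, and denote positive and negative parts by subscripts. Then
\begin{equation}\label{tail_bounds}
0\leq h'\leq C|q'|,\quad(b')_-\leq C\delta\,|(q^3)'|
\end{equation}
on $(0,\infty)$, with $C$ independent of $\delta$.

\subsection{Convexity}
We close up the profile to a sphere. The added cap will contain the values of the solution after the singular time.

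Fix an increasing diffeomorphism $\sigma:[0,\infty)\to[0,3)$ with $\sigma(r)=r$ near $0$ and $\sigma(r)=3-2r^{-2}$ for $r\geq1$. Regard $a,g,b,h$ as functions of $\sigma$, and use a dot for $d/d\sigma$. For $1\leq\sigma<3$ we have $a=g=4-\sigma$, while $b$ and $h$ vanish near $\sigma=3$. So all four functions extend smoothly to $[0,4]$ if we put
\[
a=g=4-\sigma,\quad b=h=0,\quad 3\leq\sigma\leq4.
\]
Parametrise the unit sphere $\Sigma\subset\Rl^4$ by $p=(\sin(\pi\sigma/4)\,\omega,\ \cos(\pi\sigma/4))$. The vectors $\sigma\omega$ and $(4-\sigma)\omega$ are smooth coordinates at the two poles. Hence \eqref{ansatz} defines smooth maps $U,V:\Sigma\to\Rl^4$.

\begin{proposition}\label{convexity}
If $\Lambda$ is sufficiently large, and then $\delta$ is sufficiently small, $(U,V)$ is a convex pair on $\Sigma$.
\end{proposition}
\begin{proof}
The form $U\cdot dV=(a\dot g+\Lambda^2b\dot h)\,d\sigma$ is exact. Let $p$ and $p'$ have parameters $(\sigma,\omega)$ and $(\sigma',\omega')$. Let $I$ be the closed interval with endpoints $\sigma$ and $\sigma'$, and let $T$ be the triangle of points $(\rho,\tau)\in I\times I$ such that $\rho$ lies between $\sigma$ and $\tau$. Then
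\[
B(p,p')=J_0+\Lambda^2J_+-\Lambda^2J_-+a(\sigma)g(\sigma')(1-\omega\cdot\omega'),
\]
where
\[
J_0=\iint_T\dot a(\rho)\dot g(\tau)\,d\rho\,d\tau,\quad J_\pm=\iint_T(\dot b)_\pm(\rho)\,\dot h(\tau)\,d\rho\,d\tau\geq0.
\]
In what follows, positive constants $c$, $c_0$ and $C$ do not depend on $p$, $p'$ or $\delta$.

Choose $\sigma_0\in(0,1)$ so that $\dot a$ and $\dot g$ are positive on $[0,\sigma_0]$. On $[1,4]$ both equal $-1$. Thus $J_0\geq c|I|^2$ if $I$ lies in one of these two intervals.

Otherwise, $I$ meets $[\sigma_0,1]$. Then $I'=I\cap[\sigma_0/2,2]$ has length at least $\min\{|I|,\sigma_0/2\}\geq\sigma_0|I|/8$. Since $\sigma=2$ corresponds to $r=\sqrt2$, the functions $\dot b$ and $\dot h$ have positive lower bounds on $[\sigma_0/2,2]$ which are independent of $\delta$. The set $T\cap(I'\times I')$ has area $\frac12|I'|^2$, so $J_+\geq c|I|^2$. We also have $|J_0|\leq C|I|^2$. Combining the two cases, we can fix $\Lambda$, independently of $\delta$, so that
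\[
J_0+\Lambda^2J_+\geq2c_0|I|^2\quad\text{for all }I.
\]

It remains to bound $J_-$. Extend $q$ by zero for $\sigma\geq3$, and let $q_1,q_2$ be its values at the endpoints of $I$. Since $q$ is monotone, \eqref{tail_bounds} gives
\[
J_-\leq C\delta\,(q_1^3-q_2^3)(q_1-q_2)\leq C\delta\,(q_1^2-q_2^2)^2.
\]
The function $q^2$ is Lipschitz in $\sigma$, because it equals $(3-\sigma)/(5-\sigma)$ on $[1,3]$. Hence $J_-\leq C\delta|I|^2$. For small $\delta$ we obtain
\[
B(p,p')\geq c_0|\sigma-\sigma'|^2+a(\sigma)g(\sigma')(1-\omega\cdot\omega').
\]
By the choice of $a$ and Lemma \ref{vector_part}, both $a$ and $g$ are at least $c\sin(\pi\sigma/4)$. Comparison with
\[
|p-p'|^2=2-2\cos\frac{\pi(\sigma-\sigma')}4+2\sin\frac{\pi\sigma}4\,\sin\frac{\pi\sigma'}4\,(1-\omega\cdot\omega')
\]
gives $B(p,p')\geq c|p-p'|^2$.
\end{proof}

From now on, $\Lambda$ and $\delta$ are fixed as in the proposition.

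\begin{theorem}\label{bounded_theorem}
There exist an $O(3)$-invariant potential $\Phi$ on $\Rl^3\times\Rl$ and a bounded weak solution $u$ of \eqref{system} on $\Rl\times\Rl^3$, smooth except at $(0,0)$, such that $u(0,x)=(x/|x|,0)$ and all derivatives of $u(-1,\cdot)$ are bounded.
\end{theorem}
\begin{proof}
By Proposition \ref{convexity} and Lemma \ref{extension}, there is a potential $\Psi$ with $D\Psi(V)=U$ on $\Sigma$. The maps $U$ and $V$ are equivariant, so averaging $\Psi$ over $O(3)$ preserves this identity. Let $\Phi$ be the Legendre transform of the average. Then $D\Phi(U)=V$. On the cap $\sigma\geq3$, this says that
\begin{equation}\label{cap}
D\Phi(\xi,0)=(\xi,0),\quad\xi\in\Rl^3,\ |\xi|\leq1.
\end{equation}
Define
\[
u(t,x)=U\Big(\frac x{\sqrt{-t}}\Big)\quad\text{for }t<0,\qquad u(t,\cdot)=\Big(e^{t\Delta}\frac x{|x|},\,0\Big)\quad\text{for }t\geq0.
\]
This function is bounded, and so are all derivatives of $u(-1,\cdot)=U$. It solves \eqref{system} for $t<0$ by \eqref{profile_equation}. For $t>0$ it does so by \eqref{cap}, since the heat semigroup preserves the bound $|\xi|\leq1$.

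Let $x_0\neq0$. For $t<0$ and $(t,x)$ near $(0,x_0)$, we have
\[
u=D\Phi(u)=\Big(\Big(1-\frac{2t}{|x|^2}\Big)\frac x{|x|},\,0\Big).
\]
So near $(0,x_0)$, the function $u=D\Phi(u)$ is continuous and solves the heat equation on both sides of $t=0$. It is therefore a smooth solution there.

For every $t$ we have $|\nabla u|\leq C/|x|$. For $t<0$ this follows from $|\nabla U|\leq C/r$, and for $t>0$ from the superharmonicity of $1/|x|$. Thus $\nabla u$ is locally square integrable. Finally, since $u$ is bounded, cutting off a test function on $\{|x|^2+|t|\leq\rho^2\}$ changes the distributional form of \eqref{system} by $O(\rho^3)$. Letting $\rho\to0$ shows that the equation holds across the origin.
\end{proof}

\section{Unbounded solutions}\label{unbounded_section}
We now take $\beta>0$ in \eqref{self_similar} and aim to apply Lemma \ref{homogeneous_extension}. A homogeneous potential forces the Wronskian $U\cdot\partial_rV-\partial_rU\cdot V$ to vanish. We cancel the Wronskian of the previous example with a fifth component, which solves a scalar equation of the form $\partial_t(Az)=\Delta z$. That equations of this form can have unbounded solutions is the mechanism behind the examples of Pierre and Schmitt \cite{PierreSchmitt}.

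\subsection{Deforming the profile}
For $\ell\in\{0,1\}$ and $|\beta|<1$, put $\alpha=(\ell+\beta)/2$ and
\[
G_{\ell,\beta}(r)=r^{-\beta}\Big(1+\frac1{\Gamma(\alpha)}\int_0^\infty e^{-s}s^{\alpha-1}\Big[\Big(1+\frac{4s}{r^2}\Big)^{(\ell+1-\beta)/2}-1\Big]ds\Big).
\]
The function $r^\beta G_{\ell,\beta}$ is smooth in $(\beta,r^{-2})\in(-1,1)\times[0,\infty)$, and
\[
G_{0,0}=1,\quad G_{1,0}=1+2r^{-2}.
\]
For $\alpha>0$ we have $G_{\ell,\beta}=4^{-\alpha}r^\ell f(r^2/4)$, where $f$ is Tricomi's solution of Kummer's equation $sf''+(\ell+\frac32-s)f'-\alpha f=0$; see \cite[(13.4.4)]{DLMF}. That equation says precisely that
\[
\mathcal{D}_\beta G_{0,\beta}=\Delta G_{0,\beta},\quad\mathcal{D}_\beta(G_{1,\beta}\omega)=\Delta(G_{1,\beta}\omega),\quad r>0.
\]
By analyticity in $\beta$, these identities hold for all $|\beta|<1$.

Choose $R$ so that $k=0$ on $[R-2,\infty)$. For a constant $K$, set $U_0=U-(0,K)$ and $V_0=V$. This shift changes neither \eqref{profile_equation} with $\beta=0$ nor the function $B$. It subtracts $K\Lambda h'$ from the Wronskian
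\[
W_0=U_0\cdot\partial_rV_0-\partial_rU_0\cdot V_0,
\]
which is a compactly supported function of $r$. Since $h'$ is nonnegative and not identically zero, we can fix $K$ so large that
\begin{equation}\label{sign}
\int_0^\infty rW_0(r)\gamma(r)\,dr<0,\quad\text{where }\gamma(r)=r^2e^{-r^2/4}.
\end{equation}

\begin{lemma}\label{deformation}
The pair $(U_0,V_0)$ belongs to a family $(U_\beta,V_\beta)$, $|\beta|<1$, of solutions of \eqref{profile_equation} of the form \eqref{ansatz}, which is smooth in $(\beta,y)$ and satisfies
\begin{equation}\label{exterior}
U_\beta=(G_{1,\beta}\omega,\,-Kr^{-\beta}),\quad V_\beta=(G_{1,\beta}\omega,\,0),\quad r\geq R-1.
\end{equation}
\end{lemma}
\begin{proof}
The right hand sides in \eqref{exterior} solve \eqref{profile_equation} for $r>0$. When $\beta=0$, they agree with $(U_0,V_0)$ for $r\geq R-2$. Join them to $(U_0,V_0)$ with a fixed radial cutoff on $R-2\leq r\leq R-1$. The resulting error $\mathcal{D}_\beta U-\Delta V$ has the form $(e_1(r)\omega,e_0(r))$. It is smooth in $(\beta,y)$, supported in $r\leq R-1$, and zero when $\beta=0$.

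Let $\chi\in C_c^\infty(R-2,R-1)$ be nonnegative and not identically zero. For $\ell=0,1$,
\[
\int_0^\infty r^{\ell+2}\mathcal{D}_\beta\chi\,dr=\frac{\beta-\ell-3}2\int_0^\infty r^{\ell+2}\chi\,dr\neq0.
\]
So by adding $(c_1(\beta)\chi\omega,c_0(\beta)\chi)$ to $U$, with $c_\ell$ smooth and $c_\ell(0)=0$, we can arrange that $\int_0^\infty r^{\ell+2}e_\ell\,dr=0$.

Now add to $V$ the decaying solution $Z$ of $\Delta Z=(e_1\omega,e_0)$. For $r\geq R-1$, its components are multiples of $r^{-2}\omega$ and $r^{-1}$, with coefficients proportional to these two moments. Hence $Z=0$ there, and \eqref{exterior} is preserved.
\end{proof}

Let $W_\beta=U_\beta\cdot\partial_rV_\beta-\partial_rU_\beta\cdot V_\beta$. By \eqref{exterior}, $W_\beta$ vanishes for $r\geq R-1$. The form $W_\beta\,dr=U_\beta\cdot dV_\beta-V_\beta\cdot dU_\beta$ is smooth on $\Rl^3$.

\subsection{The fifth component}
\begin{lemma}\label{fifth}
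There is a smooth function $\mu\mapsto\beta(\mu)$ near $0$, with $\beta(0)=0$ and $\beta'(0)>0$, and for each small $\mu$ there are smooth positive radial functions $A$ and $z$ on $\Rl^3$, such that
\begin{equation}\label{fifth_system}
A'=\mu W_\beta z^{-2},\quad\mathcal{D}_\beta(Az)=\Delta z.
\end{equation}
For $r\geq R$ we have $A=1$ and $z=G_{0,\beta}$. As $\mu\to0$, both $A$ and $z$ tend to $1$ in $C^1(\{r\leq R\})$.
\end{lemma}
\begin{proof}
At first, treat $A_0$, $z_0$, $\beta$ and $\mu$ as independent parameters. The integrated form of \eqref{fifth_system} on $[0,R]$ is
\begin{align*}
A(r)&=A_0+\mu\int_0^rW_\beta z^{-2}\,ds,\\
z(r)&=z_0+\int_0^r\Big(\frac s2A(s)z(s)+\frac{\beta-3}{2s^2}\int_0^s\tau^2A(\tau)z(\tau)\,d\tau\Big)ds.
\end{align*}
For $(A_0,z_0,\beta,\mu)=(1,1,0,0)$ this has the solution $A=z=1$. The linearisation there in $(A,z)\in C[0,R]^2$ is the identity minus a Volterra operator, and so is invertible. By the implicit function theorem, nearby parameters give positive solutions. These depend smoothly on the parameters in $C[0,R]^2$, and hence in $C^1[0,R]^2$. As $A'(0)=z'(0)=0$, they are $C^1$ on the ball. They are in fact smooth, by repeated use of elliptic regularity in \eqref{fifth_system}.

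It remains to solve the three matching conditions
\begin{equation}\label{matching}
A(R)=1,\quad z(R)=G_{0,\beta}(R),\quad z'(R)=G_{0,\beta}'(R).
\end{equation}
In this proof a dot denotes a first variation at $(1,1,0,0)$. From \eqref{fifth_system},
\[
\dot A'=\dot\mu W_0,\quad(\gamma\dot z')'=\tfrac12\gamma\,(\dot\beta+\dot\mu rW_0).
\]
The variation $\dot G$ of $G_{0,\beta}$ satisfies $(\gamma\dot G')'=\frac12\gamma\dot\beta$, and $\gamma\dot G'\to0$ at infinity. Integrating over $[0,R]$ and $[R,\infty)$ respectively, we find
\begin{equation}\label{variation}
\gamma(R)\big(\dot z'(R)-\dot G'(R)\big)=\frac12\int_0^\infty\gamma\,(\dot\beta+\dot\mu rW_0)\,dr.
\end{equation}
Suppose that $\dot\mu=0$ and that the linearisation of \eqref{matching} holds. Then $\dot\beta=0$ by \eqref{variation}, so $\dot A$ and $\dot z$ are constant, and the first two conditions make them zero. Thus \eqref{matching} determines $(A_0,z_0,\beta)$ as a smooth function of $\mu$. By \eqref{variation} and \eqref{sign},
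\[
\beta'(0)=-\frac{\int_0^\infty rW_0\gamma\,dr}{\int_0^\infty\gamma\,dr}>0.
\]
Since $W_\beta=0$ on $[R-1,R]$, uniqueness for ordinary differential equations gives $A=1$ and $z=G_{0,\beta}$ on that interval. We extend $A$ and $z$ by the same formulas.
\end{proof}

\subsection{The homogeneous potential}
\begin{theorem}\label{unbounded_theorem}
For every sufficiently small $\beta>0$ there exist a potential $\Phi$ on $\Rl^5$ and a weak solution $u$ of \eqref{system} on $Q_1\subset\Rl\times\Rl^3$, smooth on $\overline{Q_1}\setminus\{(0,0)\}$, such that $|u|$ is comparable to $(|x|^2+|t|)^{-\beta/2}$.
\end{theorem}
\begin{proof}
Every small $\beta>0$ equals $\beta(\mu)$ for a small $\mu>0$. By Lemmas \ref{deformation} and \ref{fifth}, the maps
\[
\mathbf{U}=(\sqrt\mu\,U_\beta,\,Az),\quad\mathbf{V}=(\sqrt\mu\,V_\beta,\,z)
\]
solve \eqref{profile_equation}.

Identify $\Sigma_0=\{\sigma\leq3\}$ with a closed Euclidean ball by the coordinate $p=\sigma\omega$. Near its boundary, $r^{-2}=(3-\sigma)/2$. It follows from \eqref{exterior} that
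\[
\widetilde U=U_\beta/z,\quad\widetilde V=V_\beta/z
\]
are smooth on $\Sigma_0$, and that they tend to $U_0$ and $V_0$ in $C^1(\Sigma_0)$ as $\mu\to0$. Put $N=A+\mu\widetilde U\cdot\widetilde V$. The first equation in \eqref{fifth_system} says that $dA=\mu(\widetilde U\cdot d\widetilde V-\widetilde V\cdot d\widetilde U)$. Therefore
\begin{equation}\label{dN}
dN=2\mu\,\widetilde U\cdot d\widetilde V.
\end{equation}
In particular, $\widetilde U\cdot d\widetilde V$ is exact. The function $B$ of the pair $(\widetilde U,\widetilde V)$ is the line integral
\[
\widetilde B(p,p')=\int_{[p,p']}(\widetilde U-\widetilde U(p))\cdot d\widetilde V.
\]
Convergence in $C^1$ implies that $(\widetilde B-B)/|p-p'|^2\to0$ uniformly. By Proposition \ref{convexity}, $\widetilde B\geq c|p-p'|^2$ for small $\mu$, with $c>0$ independent of $\mu$.

Since $N\to1$ uniformly, we may define
\[
\widehat U=N^{-1/2}(\sqrt\mu\,\widetilde U,\,A),\quad\widehat V=N^{-1/2}(\sqrt\mu\,\widetilde V,\,1).
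\]
Then $\widehat U\cdot\widehat V=1$. By \eqref{dN},
\[
A(p)+\mu\widetilde U(p)\cdot\widetilde V(p')=\tfrac12\big(N(p)+N(p')\big)-\mu\widetilde B(p,p'),
\]
and so
\[
\sqrt{N(p)N(p')}\,\big(1-\widehat U(p)\cdot\widehat V(p')\big)=\mu\widetilde B(p,p')-\tfrac12\big(\sqrt{N(p)}-\sqrt{N(p')}\big)^2.
\]
Using \eqref{dN} again, the right hand side is at least $(c\mu-C\mu^2)|p-p'|^2$. Hence Lemma \ref{homogeneous_extension} applies to $(\widehat U,\widehat V)$ for small $\mu$.

Define $u$ and $v$ from $\mathbf{U}$ and $\mathbf{V}$ by \eqref{self_similar}. Then $u=s\widehat U$ and $v=s\widehat V$, where $s=(-t)^{-\beta/2}z\sqrt N$. As $z$ is comparable to $(1+r^2)^{-\beta/2}$, the factor $s$ is comparable to $(|x|^2+|t|)^{-\beta/2}$. In particular it has a lower bound $s_0>0$ on $Q_1$. Lemma \ref{homogeneous_extension} now gives a potential $\Psi$ with $u=D\Psi(v)$ on $Q_1$, and we let $\Phi$ be its Legendre transform.

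Near $(0,x_0)$ with $x_0\neq0$, the function $|x|^\beta u$ is a smooth function of $t/|x|^2$ and $x/|x|$. So $u$ is smooth up to $t=0$ away from the origin. Finally, $|\nabla u|\leq C|x|^{-1-\beta}$, which is square integrable on $Q_1$ when $\beta<\frac12$.
\end{proof}

\begin{remark}
The construction gives no information on the largest possible exponent $\beta$ or on the stability of the singularities. We also do not know whether singularities occur for $m=2$ or $m=3$.
\end{remark}

\section{Regularity for functions of matrices}\label{trace_section}
In this section $d$ and $n$ are arbitrary, and $\phi=F'$ is smooth with $\nu\leq\phi'\leq\nu^{-1}$. By \eqref{lowner}, the results of Section \ref{preliminaries_section} apply to \eqref{matrix_equation}. Let $\lambda_1(u)\geq\cdots\geq\lambda_n(u)$ be the eigenvalues of $u\in\Hm_n$.

\begin{lemma}\label{ky_fan}
If $u$ is a weak solution of \eqref{matrix_equation} and $1\leq j\leq n$, then in the sense of distributions
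\[
\partial_t\sum_{i=1}^j\lambda_i(u)\leq\Delta\sum_{i=1}^j\phi(\lambda_i(u)).
\]
\end{lemma}
\begin{proof}
By Ky Fan's maximum principle, $S(u)=\sum_{i\leq j}\lambda_i(u)$ is the maximum of $\tr(Pu)$ over all $0\leq P\leq1$ with $\tr P=j$. So $S$ is convex and Lipschitz. Its subdifferential $\partial S(u)$ is the set of maximisers, that is, of matrices $P$ with
\[
\tr P=j,\quad 1_{(\lambda_j(u),\infty)}(u)\leq P\leq1_{[\lambda_j(u),\infty)}(u).
\]
Put $v=\phi(u)$. Since $\phi$ is strictly increasing, $\partial S(v)=\partial S(u)$ and $S(v)=\sum_{i\leq j}\phi(\lambda_i(u))$.

Let $S_\varepsilon$ be a mollification of $S$. By Lemma \ref{strong} and convexity, $\Delta S_\varepsilon(v)\geq\tr(DS_\varepsilon(v)\Delta v)$. Along a sequence $\varepsilon\to0$, the matrices $DS_\varepsilon(v)$ converge weak$^*$ in $L_\infty$ to some $P$. Passing to the limit in
\[
S_\varepsilon(v+\xi)\geq S_\varepsilon(v)+\tr(DS_\varepsilon(v)\xi),
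\]
for a countable dense set of $\xi\in\Hm_n$, shows that $P\in\partial S(v)=\partial S(u)$ almost everywhere. Moreover,
\[
\Delta S(v)\geq\tr(P\Delta v)=\tr(P\partial_tu).
\]
At almost every $(t,x)$, both $u$ and $S(u)$ are differentiable in time, and $s\mapsto S(u(s,x))-\tr(P(t,x)u(s,x))$ is minimal at $s=t$. Hence $\tr(P\partial_tu)=\partial_tS(u)$.
\end{proof}

We will use the weak Harnack inequality of Moser and Trudinger \cite{Trudinger} in the following form. Let $f\geq0$ be bounded on $\{t<0\}$, with locally square integrable gradient. Suppose that $\partial_tf\geq\dv(\kappa\nabla f)$, where $\kappa$ is measurable and $\nu\leq\kappa\leq\nu^{-1}$. Then for every $\rho>0$ and every compact set $\mathcal{C}\subset\{t<-\rho^2\}$,
\begin{equation}\label{harnack}
\int_{\mathcal{C}}f\leq C(\mathcal{C},\rho,\nu,d)\operatorname*{ess\,inf}_{Q_\rho}f.
\end{equation}
The idea of applying such an inequality to a scalar subsolution in order to make the energy of a system small goes back to Caffarelli \cite{Caffarelli}. Here we apply it to one eigenvalue after another.

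\begin{theorem}\label{trace_theorem}
Every bounded $\Hm_n$-valued weak solution $u$ of \eqref{matrix_equation} on $Q_1$ is regular.
\end{theorem}
\begin{proof}
Fix $X=(t_0,x_0)\in(-1,0]\times B(0,1)$, and put $u_R(t,x)=u(t_0+R^2t,x_0+Rx)$. For each $L>0$, the energy inequality and the Aubin--Lions lemma show that these functions are precompact in $L_2(Q_L)$ as $R\to0$. Let $\mathcal{T}$ be the set of limits along sequences $R\to0$, with convergence in $L_2(Q_L)$ for all $L$. This set is nonempty, compact and invariant under parabolic dilations. Its elements are bounded weak solutions on $\{t<0\}$. By Lemma \ref{epsilon_regularity}, it suffices to show that $\mathcal{T}$ contains a constant.

We prove by induction on $j$ that some $w\in\mathcal{T}$ has $\lambda_1(w),\ldots,\lambda_j(w)$ constant. For $j=0$ there is nothing to prove. Given such a $w$ with $j<n$, put $\lambda=\lambda_{j+1}(w)$. By Lemma \ref{ky_fan},
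\[
\partial_t\lambda\leq\Delta\phi(\lambda)=\dv(\phi'(\lambda)\nabla\lambda).
\]
Let $\lambda_*$ be the essential supremum of $\lambda$ on $\{t<0\}$, and apply \eqref{harnack} to $f_L(t,x)=\lambda_*-\lambda(L^2t,Lx)$. The essential infimum of $f_L$ on $Q_\rho$ equals that of $\lambda_*-\lambda$ on $Q_{L\rho}$, which tends to zero as $L\to\infty$. So $f_L\to0$ in $L_1$ on compact subsets of $\{t<0\}$. A subsequence of $w(L^2t,Lx)$ converges in $\mathcal{T}$, and the first $j+1$ eigenvalues of its limit are constant. This completes the induction.

Take $w\in\mathcal{T}$ with all eigenvalues constant, and let $v=\phi(w)$. Then $\tr F(w)$ and $\tr(v^2)$ are constant. By Lemma \ref{strong},
\[
0=\partial_t\tr F(w)=\tr(v\Delta v)=\tfrac12\Delta\tr(v^2)-|\nabla v|^2=-|\nabla v|^2.
\]
Thus $\nabla w=0$ and $\partial_tw=\Delta v=0$, so $w$ is constant.
\end{proof}

\begin{remark}\label{radial_remark}
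Let $\Phi(\xi)=F(|\xi|)$ be a radial potential on $\Rl^m$, with $F$ even. Then $\phi=F'$ is odd, and
\[
\phi\left(\begin{pmatrix}0&\xi^{T}\\ \xi&0\end{pmatrix}\right)=\begin{pmatrix}0&D\Phi(\xi)^{T}\\ D\Phi(\xi)&0\end{pmatrix}.
\]
So a solution of \eqref{system} gives a solution of \eqref{matrix_equation} with values in $\Hm_{m+1}$. For smooth uniformly convex potentials, Theorem \ref{trace_theorem} therefore contains the regularity theorem of \cite{Trokhimtchouk}.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Bhatia} R.~Bhatia, \emph{Matrix analysis}, Springer, New York, 1997.

\bibitem{BRZ} M.~Braukhoff, C.~Raithel and N.~Zamponi, \emph{Partial H\"older regularity for solutions of a class of cross-diffusion systems with entropy structure}, J. Math. Pures Appl. \textbf{166} (2022), 30--69.

\bibitem{Brezis} H.~Brezis, \emph{Monotonicity methods in Hilbert spaces and some applications to nonlinear partial differential equations}, Contributions to nonlinear functional analysis, Academic Press, New York, 1971, 101--156.

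\bibitem{Caffarelli} L.~Caffarelli, \emph{Regularity theorems for weak solutions of some nonlinear systems}, Comm. Pure Appl. Math. \textbf{35} (1982), 833--838.

\bibitem{Campanato} S.~Campanato, \emph{Equazioni paraboliche del secondo ordine e spazi $\mathcal{L}^{2,\theta}(\Omega,\delta)$}, Ann. Mat. Pura Appl. \textbf{73} (1966), 55--102.

\bibitem{CDF} J.~A.~Ca\~nizo, L.~Desvillettes and K.~Fellner, \emph{Improved duality estimates and applications to reaction-diffusion equations}, Comm. Partial Differential Equations \textbf{39} (2014), 1185--1204.

\bibitem{Ghomi} M.~Ghomi, \emph{Strictly convex submanifolds and hypersurfaces of positive curvature}, J. Differential Geom. \textbf{57} (2001), 239--271.

\bibitem{GG} M.~Giaquinta and E.~Giusti, \emph{Partial regularity for the solutions to nonlinear parabolic systems}, Ann. Mat. Pura Appl. \textbf{97} (1973), 253--266.

\bibitem{GS} M.~Giaquinta and M.~Struwe, \emph{On the partial regularity of weak solutions of nonlinear parabolic systems}, Math. Z. \textbf{179} (1982), 437--451.

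\bibitem{Jungel} A.~J\"ungel, \emph{The boundedness-by-entropy method for cross-diffusion systems}, Nonlinearity \textbf{28} (2015), 1963--2001.

\bibitem{LSU} O.~A.~Ladyzhenskaya, V.~A.~Solonnikov and N.~N.~Ural'tseva, \emph{Linear and quasilinear equations of parabolic type}, Amer. Math. Soc., Providence, 1968.

\bibitem{Mooney} C.~Mooney, \emph{Finite time blowup for parabolic systems in two dimensions}, Arch. Ration. Mech. Anal. \textbf{223} (2017), 1039--1055.

\bibitem{MooneySavin} C.~Mooney and O.~Savin, \emph{Some singular minimizers in low dimensions in the calculus of variations}, Arch. Ration. Mech. Anal. \textbf{221} (2016), 1--22.

\bibitem{DLMF} F.~W.~J.~Olver, D.~W.~Lozier, R.~F.~Boisvert and C.~W.~Clark (eds.), \emph{NIST handbook of mathematical functions}, Cambridge University Press, 2010.

\bibitem{Onsager} L.~Onsager, \emph{Theories and problems of liquid diffusion}, Ann. New York Acad. Sci. \textbf{46} (1945), 241--265.

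\bibitem{PierreSchmitt} M.~Pierre and D.~Schmitt, \emph{Blowup in reaction-diffusion systems with dissipation of mass}, SIAM J. Math. Anal. \textbf{28} (1997), 259--269.

\bibitem{Schlag} W.~Schlag, \emph{Schauder and $L^p$ estimates for parabolic systems via Campanato spaces}, Comm. Partial Differential Equations \textbf{21} (1996), 1141--1175.

\bibitem{SJ} J.~Star\'a and O.~John, \emph{Some (new) counterexamples of parabolic systems}, Comment. Math. Univ. Carolin. \textbf{36} (1995), 503--510.

\bibitem{SJM} J.~Star\'a, O.~John and J.~Mal\'y, \emph{Counterexample to the regularity of weak solution of the quasilinear parabolic system}, Comment. Math. Univ. Carolin. \textbf{27} (1986), 123--136.

\bibitem{SverakYan} V.~\v Sver\'ak and X.~Yan, \emph{A singular minimizer of a smooth strongly convex functional in three dimensions}, Calc. Var. Partial Differential Equations \textbf{10} (2000), 213--221.

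\bibitem{Trokhimtchouk} M.~Trokhimtchouk, \emph{Everywhere regularity of certain nonlinear diffusion systems}, Calc. Var. Partial Differential Equations \textbf{37} (2010), 407--422.

\bibitem{Trudinger} N.~S.~Trudinger, \emph{Pointwise estimates and quasilinear parabolic equations}, Comm. Pure Appl. Math. \textbf{21} (1968), 205--226.

\bibitem{Wiegner} M.~Wiegner, \emph{Global solutions to a class of strongly coupled parabolic systems}, Math. Ann. \textbf{292} (1992), 711--727.

\end{thebibliography}

\end{document}
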